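\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\Sym}{\mathbb S}
\newcommand{\W}{\mathscr W}
\newcommand{\E}{\mathscr E}
\newcommand{\LL}{\mathscr L}
\newcommand{\CC}{\mathscr C}
\newcommand{\U}{\mathcal U}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\dd}{\,\textnormal d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inter}{int}
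\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Wild Equilibria]{Wild Equilibria:\\ Inner-Variational Equations Beyond the Dirichlet Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An energy-minimal invertible deformation is in general only known to satisfy two equilibrium equations, the energy-momentum equation and Cauchy's equation. For the planar Dirichlet energy the first is the Hopf-Laplace equation, whose monotone solutions are locally Lipschitz and energy-minimal. We prove that this theory does not extend to the standard energies of Nonlinear Elasticity. For compressible neo-Hookean materials and a broad class of Ogden materials, in every dimension, we construct homeomorphisms of finite energy that satisfy both equations, take arbitrary smooth diffeomorphic boundary values, and on no open set are Lipschitz or satisfy the Lagrange-Euler equation. Such solutions exist arbitrarily close to the identity in the energy norm. For the planar $p$-harmonic energy we prove that all homeomorphic solutions of the energy-momentum equation are $p$-harmonic if and only if $p=2$.
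\end{abstract}

\maketitle

\section{Introduction}

Let $\X\subset\R^d$, $d\ge2$, be a bounded domain, let $g$ be an orientation-preserving $\CC^\infty$-diffeomorphism defined near $\overline\X$, and put $\Y=g(\X)$. We write $\M$ for the set of $d\times d$ matrices with positive determinant, and $J_h=\det Dh$. A basic task of Nonlinear Elasticity and of Geometric Function Theory is to minimize
\begin{equation}\label{energy}
\E[h]=\int_\X W(Dh)\dd x,\qquad W\colon\M\to[0,\infty),
\end{equation}
among homeomorphisms $h\colon\overline\X\to\overline\Y$ equal to $g$ on $\partial\X$, and their limits.

The variation $h+t\xi$ may destroy injectivity, so the Lagrange-Euler equation $\dv DW(Dh)=0$ cannot be derived in the usual way. One may, however, compose $h$ with diffeomorphisms of $\X$ or of $\Y$. In terms of
\[
T(F)=W(F)I-F^{\top}DW(F),\qquad K(F)=DW(F)F^{\top},
\]
these two variations give the \emph{energy-momentum} (or inner-variational) equation and \emph{Cauchy's} equation,
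\begin{align}
\int_\X T(Dh):D\xi\dd x&=0\qquad\text{for all }\xi\in\CC_c^\infty(\X,\R^d),\label{EM}\\
\int_\X K(Dh):D\zeta(h)\dd x&=0\qquad\text{for all }\zeta\in\CC_c^\infty(\Y,\R^d).\label{Cauchy}
\end{align}
Integrability of $T(Dh)$, respectively $K(Dh)$, is understood to be part of the equation. Ball \cite{Ba84,Ba02} showed that minimizers satisfy \eqref{EM} and \eqref{Cauchy} under growth conditions that allow $W(F)\to\infty$ as $\det F\to0$.

For $d=2$ and $W(F)=|F|^2$, equation \eqref{EM} is the Hopf-Laplace equation $\partial_{\bar z}(h_z\overline{h_{\bar z}})=0$. By the work of Iwaniec, Kovalev and Onninen, it supports a complete theory on its own.

\begin{theorem}[\cite{IKOlip,IKOhopf,IO}]\label{known}
Let $h\in\W^{1,2}(\X,\R^2)$ solve the Hopf-Laplace equation. If $J_h\ge0$ a.e., then $h$ is locally Lipschitz. If $h$ is a homeomorphism, then it is harmonic. If $h$ is a monotone map between closed Jordan domains, the target is Lipschitz, and the boundary values are those of a $\W^{1,2}$-homeomorphism, then $h$ has the least energy among such maps. It is unique when the target is somewhere convex.
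\end{theorem}

Kangasniemi, Koski and Onninen \cite{KKO} later showed that monotonicity follows here from $J_h\ge0$. Regularity theorems for \eqref{EM} are also available for certain conformally invariant energies \cite{IKOlip,MY} and, for quasiconformal solutions, for the area \cite{HMT}. For energies that blow up at zero Jacobian, Bauman, Owen and Phillips \cite{BOP} proved, under structural assumptions, that $\CC^{1,\beta}$ solutions are classical. Iwaniec and Onninen \cite{IO} put forward monotone solutions of the inner-variational equation as deformations of hyperelastic bodies. This leads to the following question.

\begin{question}\label{Q}
Does Theorem~\ref{known} have a counterpart for the $p$-harmonic and the neo-Hookean energies? If \eqref{EM} is not enough, do \eqref{EM}, \eqref{Cauchy} and injectivity together imply any regularity, uniqueness or minimality?
\end{question}

Both answers are negative. We begin with a special case. A \emph{barrier} is a convex $\CC^1$-function $H\colon(0,\infty)\to[0,\infty)$ with $H(0+)=\infty$.

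\begin{theorem}\label{disk}
Let $\X$ be the unit disk and $W(F)=|F|^p+H(\det F)$, where $1<p<\infty$ and $H$ is either zero or a barrier. The identity is the only homeomorphic solution of \eqref{EM} in $\W^{1,p}$ with finite energy and identity boundary values if and only if $p=2$ and $H\equiv0$.
\end{theorem}

The general statements involve the behavior of $W$ under large shear.

\begin{definition}\label{shear}
Let $\Phi(F)=\phi(\lambda_1,\dots,\lambda_d)\ge0$ be a symmetric $\CC^1$-function of the singular values of $F\in\M$. We say that $\Phi$ has \emph{shear growth} $p\in(1,\infty)$ if, for some $c>0$,
\[
\frac{\phi}{\lambda_1^p}\to c,\qquad
\frac{\lambda_1\partial_1\phi}{\lambda_1^p}\to cp,\qquad
\frac{\partial_i\phi}{\lambda_1^p}\to0\quad(i\ge2)
\]
whenever $\lambda_1\to\infty$ and $\lambda_2,\dots,\lambda_d$ stay bounded above.
\end{definition}

Examples are $|F|^p$, $(1+|F|^2)^{p/2}$ and $\sum\lambda_i^p$. Our solutions will be as far from interpenetration of matter as one could wish.

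\begin{definition}
A \emph{deformation} is a homeomorphism $h\colon\overline\X\to\overline\Y$ of class $\W^{1,p}$ with $h=g$ on $\partial\X$, $J_h>0$ a.e.\ and $\E[h]<\infty$, such that $h$ and $h^{-1}$ preserve null sets and are H\"older continuous with every exponent less than one.
\end{definition}

\begin{theorem}[Energies without a barrier]\label{thmA}
Let $d=2$ and let $W$ have shear growth $p\ne2$. For every $g$ and every $\varepsilon>0$ there is a deformation $h$ that solves \eqref{EM} and has the following properties.
\begin{enumerate}[\rm(i)]
\item $\|h-g\|_{\LL^\infty}+\|Dh-Dg\|_{\LL^1}<\varepsilon$.
\item $|Dh|^p\log(2+|Dh|)$ is not integrable on any nonempty open set.
\item If $g$ is itself a solution, then $\|Dh-Dg\|_{\LL^p}+|\E[h]-\E[g]|<\varepsilon$.
\end{enumerate}
Moreover, $|J_h-J_g|<\varepsilon$ almost everywhere.
\end{theorem}

For $W=|F|^p$ these maps are nowhere $p$-harmonic, since $p$-harmonic maps are of class $\CC^1$ \cite{Uh,To}. Our main result concerns the full system.

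\begin{theorem}[Both equilibrium equations]\label{thmB}
Let $1<p<\infty$, and suppose that either
\begin{enumerate}[\rm(A)]
\item $d\ge2$ and $W(F)=\Phi(F)+H(\det F)$, where $\Phi$ has shear growth $p$ and $H$ is any barrier, or
\item $d=2$ and $W(F)=|F|^p\big(1+(\det F)^{1-p}\big)$.
\end{enumerate}
If $p<d$, assume that $J_g$ is constant. Then for every $\varepsilon>0$ there is a deformation $h$ that solves both \eqref{EM} and \eqref{Cauchy} and satisfies {\rm(i)--(iii)}, where ``solution'' now refers to both equations. The stress $DW(Dh)$ is not integrable on any nonempty open set. In case {\rm(A)} the essential infimum of $J_h$ on every such set is zero.
\end{theorem}

Case (B) is the total energy $\int_\X|Dh|^p+\int_\Y|Dh^{-1}|^p$; see \cite{IOtotal} for $p=2$.

\begin{remark}
When $p\ge d$, every diffeomorphism is thus a $\W^{1,1}$-limit of equilibria. When $p<d$ and $\X$ is smooth, the assumption on $J_g$ does not restrict the boundary values, by the theorem of Dacorogna and Moser \cite{DM}. Taking for $g$ the identity, we obtain infinitely many equilibria with identity boundary values. In contrast, on star-shaped domains and for strictly quasiconvex $W$, affine data admit only one classical solution \cite{KS} and, under growth conditions, only one weak solution of \eqref{EM} together with the Lagrange-Euler equation \cite{Ta}. So Cauchy's equation cannot replace the Lagrange-Euler equation in that theorem.
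\end{remark}

Irregular solutions of \eqref{EM} have been found before: folded maps \cite{IVV}, a $\CC^1$ solution with one singular point \cite{BOP}, and the examples of Sivaloganathan and Spector \cite{SS}. M\"uller and \v Sver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz} constructed nowhere $\CC^1$ solutions of the Lagrange-Euler equation for specially designed quasiconvex and polyconvex integrands. For polyconvex integrands their method breaks down once \eqref{EM} is imposed as well \cite{DDKT}; see also \cite{GT}. We know of no earlier homeomorphism that is irregular on every open set and solves both \eqref{EM} and \eqref{Cauchy} for an elastic energy.

The proof is by convex integration. Laminates are used as in \cite{MS}. Unbounded laminates go back to Faraco \cite{Fa}; they were applied to elliptic equations in \cite{AFS,CT} and to Sobolev homeomorphisms in \cite{FMO}. The use of a defect stress and of an inverse divergence comes from De Lellis and Sz\'ekelyhidi \cite{DS}, and concentration plays a role similar to that in \cite{MoS}. The mechanism specific to our problem is as follows. We let the equations hold up to defect stresses, and push a fixed portion of these into very thin layers. Inside the layers we shear the material, and in Theorem~\ref{thmB} also adjust its volume, until its true stress is as large as the defect. This absorbs a fixed portion of the defect and leaves a remainder that can be pushed into layers again. The main difficulty is that \eqref{EM} lives in $\X$ and \eqref{Cauchy} in $\Y$, while the same layers must serve for both.

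\emph{In summary}, a regularity theory for energy-minimal deformations of these materials has to use minimality beyond the two equilibrium equations. Our theorems make no claim about the minimizers themselves.

\section{Prerequisites}

We denote by $\Sym$ the symmetric $d\times d$ matrices, by $|F|$ the Hilbert-Schmidt norm, and by $\cof F=(\det F)F^{-\top}$ the cofactor matrix. The vector $(\cof F)n$ depends only on the restriction of $F$ to $n^\perp$, and is normal to $F(n^\perp)$. The determinant is affine along rank-one lines.

\subsection{Stresses under large shear}
All our energies are functions of the singular values. If $F=\sum\lambda_i\,u_i\otimes v_i$ is a singular value decomposition, then $D\Phi(F)=\sum\partial_i\phi\;u_i\otimes v_i$. Hence $T$ and $K$ take values in $\Sym$. Also,
\begin{equation}\label{trace}
\tr T+\tr K=d\,W .
\end{equation}

\begin{lemma}\label{asym}
Let $\Phi$ have shear growth $p$, with stresses $T_\Phi$ and $K_\Phi$. Let $b,n$ be unit vectors and $F_k=\gamma_k\,b\otimes n+O(1)\in\M$, where $\gamma_k\to\infty$. With $N_k=c\gamma_k^p$ we have
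\[
\frac{T_\Phi(F_k)}{N_k}\to I-p\,n\otimes n,\qquad
\frac{K_\Phi(F_k)}{N_k}\to p\,b\otimes b,\qquad
\frac{D\Phi(F_k)}{N_k}\to0 .
\]
\end{lemma}

\begin{proof}
The largest singular value is $\gamma_k+O(1)$, the others are bounded, and $u_1\otimes v_1\to b\otimes n$. Now apply Definition~\ref{shear}.
\end{proof}

\subsection{Inverting the divergence}

\begin{lemma}\label{antidiv}
Let $\Xi_m\in\LL^\infty(\R^d,\Sym)$ be supported in a fixed compact set. Suppose that $\Xi_m\to0$ as distributions and that $\dv\Xi_m$ is bounded in $\LL^\infty$. Then there are continuous $G_m\colon\R^d\to\Sym$ with $\dv G_m=\dv\Xi_m$ and $G_m\to0$ locally uniformly.
\end{lemma}

\begin{proof}
Let $w_m$ be the Newtonian potential with $\Delta w_m=\dv\Xi_m$, and put $G_m=Dw_m+Dw_m^\top-(\dv w_m)I$. Then $\dv G_m=\Delta w_m$. Since $\dv\Xi_m\to0$ weakly$^*$ in $\LL^\infty$, the fields $Dw_m$ are locally equicontinuous and tend to zero pointwise.
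\end{proof}

\subsection{Limits of convex cones}

\begin{lemma}\label{cones}
Let $\mathcal C_k$ be convex cones in a finite-dimensional space, and let $\mathcal C$ be a convex cone generated by limits of sequences $w_k\in\mathcal C_k$. If $z_k\to z\in\inter\mathcal C$, then $z_k\in\inter\mathcal C_k$ for large $k$.
\end{lemma}

\begin{proof}
The point $z$ is interior to a simplex with vertices in $\mathcal C$, and each vertex is a limit of points of $\mathcal C_k$.
\end{proof}

\section{The iteration process}

\subsection{Setting and notation}
A \emph{state} is a triple $Z=(F,A,B)\in\M\times\Sym\times\Sym$. Here $A$ is a candidate for the energy-momentum tensor and $B$ a candidate for the Cauchy stress. The \emph{defects} of $Z$ are
\[
R(Z)=A-T(F),\qquad S(Z)=(\det F)B-K(F).
\]
Let $\U$ be an open set of states.

\begin{definition}
A \emph{subsolution} in $\U$ consists of a bi-Lipschitz homeomorphism $h\colon\overline\X\to\overline\Y$ equal to $g$ on $\partial\X$, and divergence-free fields $\mathbf A\in\LL^\infty(\X,\Sym)$, $\mathbf B\in\LL^\infty(\Y,\Sym)$, with the following property. On an open set of full measure in $\X$, called the \emph{regular set}, $h$ is smooth and
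\[
\ZZ=(Dh,\mathbf A,\mathbf B\circ h)
\]
is continuous, with values in a compact subset of $\U$.
\end{definition}

\begin{definition}
A state $Z$ \emph{splits} into states $Z_i=(F_i,A_i,B_i)$, $i=1,2$, with weights $t_i>0$, $t_1+t_2=1$, if for some unit vector $n$ and some $a\in\R^d$, possibly zero,
\begin{gather*}
F_1-F_2=a\otimes n,\qquad(A_1-A_2)n=0,\qquad(B_1-B_2)(\cof F)n=0,\\
F=\sum t_iF_i,\qquad A=\sum t_iA_i,\qquad(\det F)B=\sum t_i(\det F_i)B_i .
\end{gather*}
Finitely many successive splittings, starting from $Z$, produce a probability measure $\mu=\sum\mu_i\delta_{Z_i}$, called a \emph{laminate with root} $Z$. All states met on the way, including $Z$ and the $Z_i$, are its \emph{nodes}. It is a laminate \emph{in} $\U$ if its nodes lie in $\U$.
\end{definition}

The segments joining the nodes are not required to lie in $\U$.

\subsection{Inserting layers}

\begin{lemma}\label{layers}
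Let $\mu=\sum\mu_i\delta_{Z_i}$ be a laminate in $\U$ with root $Z$, and let $\eta>0$. There is $\rho>0$ with the following property. Suppose that a subsolution satisfies $|\ZZ-Z|<\rho$ on an open subset $\Omega$ of its regular set. Then for every $\varepsilon>0$ there is a subsolution $(h',\mathbf A',\mathbf B')$ in $\U$ such that
\begin{enumerate}[\rm(1)]
\item $h'=h$ outside a compact subset of $\Omega$, $|h'-h|<\varepsilon$, and $|\ZZ'-\ZZ|<\varepsilon$ a.e.\ outside $\Omega$;
\item almost everywhere in $\Omega$, $\ZZ'$ is within $\eta$ of a node of $\mu$;
\item there are disjoint open sets $\Omega_i\subset\Omega$ in the new regular set with $|\Omega_i|\ge(1-\varepsilon)\mu_i|\Omega|$ and $|\ZZ'-Z_i|<\eta$ on $\Omega_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one splitting. The general case follows by induction: perform the first splitting with a tolerance smaller than the numbers $\rho$ of the two remaining laminates, and continue in $\Omega_1$ and $\Omega_2$. We may assume that the closed $\eta$-neighborhoods of the nodes lie in $\U$.

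Choose finitely many disjoint closed balls in $\Omega$ and a smooth function $0\le\chi<1$, supported in their interiors, with $\int\chi>(1-\varepsilon)|\Omega|$. We describe the construction in one such ball $\B$. It depends on a parameter $m\to\infty$.

\smallskip
\emph{Step 1. The map.} Put
\[
\varphi_0=m\,x\cdot n,\qquad\varphi_1=\varphi_0-t_1\chi,\qquad\varphi_2=\varphi_0-\chi,
\]
and let $u\in[0,1)$ be the fractional part of $\varphi_0$. Define
\begin{gather*}
\Omega_1=\{0<u<t_1\chi\},\qquad\Omega_2=\{t_1\chi<u<\chi\},\\
h_m=h+\frac am\max\big\{0,\min\{t_2u,\;t_1(\chi-u)\}\big\}.
\end{gather*}
Then $\mathbf 1_{\Omega_i}\to t_i\chi$ weakly$^*$. The map $h_m$ is Lipschitz, $h_m-h=O(1/m)$, and
\begin{equation}\label{Dhm}
Dh_m=Dh+F_i-F+O(1/m)\quad\text{on }\Omega_i,
\end{equation}
while $Dh_m=Dh$ a.e.\ elsewhere.

The segment $[F_1,F_2]$ lies in $\M$. If $\rho$ is small and $m$ is large, then $Dh_m$ takes values on $\B$ in a compact convex neighborhood of this segment, contained in $\M$. Hence $h_m(x)-h_m(x')=M(x-x')$ for $x,x'\in\B$, with $M$ in that neighborhood. So $h_m$ is bi-Lipschitz on $\B$, uniformly in $m$. It agrees with $h$ near $\partial\B$, and therefore $h_m(\B)=h(\B)$. Consequently $h_m\colon\overline\X\to\overline\Y$ is a bi-Lipschitz homeomorphism.

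\smallskip
\emph{Step 2. The field in $\Y$.} Let $Q(x)$ be the orthogonal projection with kernel spanned by $(\cof Dh(x))n$, and set
\[
J_i=\det(Dh+F_i-F),\qquad E_i=\frac{\det F_i}{J_i}\,Q(B_i-B)Q,\qquad i=1,2 .
\]
These are smooth on $\B$. Since $\det F=\sum t_i\det F_i$, the definition of a splitting gives
\begin{equation}\label{mean}
t_1J_1E_1+t_2J_2E_2=0 .
\end{equation}
It also shows that $B_i-B$ is a multiple of $B_1-B_2$, and so annihilates $(\cof F)n$. Thus $E_i$ is as close to $B_i-B$ as we wish when $\rho$ is small.

On the hypersurfaces $\{\varphi_i\in\mathbb Z\}$, $i=0,1,2$, the map $h_m$ agrees with the smooth map $f_i$, where $f_0=f_2=h$ and $f_1=h+t_1t_2\chi a/m$. Let $Q_i(x)$ be the orthogonal projection with kernel spanned by $(\cof Df_i)\nabla\varphi_i$. Then $Q_i-Q=O(1/m)$ in $\CC^1(\B)$, and $Q_i=Q$ off the support of $\chi$. Put
\[
C_0=E_1,\qquad C_1=E_2-E_1,\qquad C_2=-E_2 .
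\]
With $\beta$ the $1$-periodic function equal to $\frac12-u$ for $0\le u<1$, define
\[
\Xi_m=\chi\,(t_1E_1+t_2E_2)+\sum_{i=0}^2\beta(\varphi_i)\,Q_iC_iQ_i .
\]
Since $\sum C_i=0$, this symmetric field vanishes off the support of $\chi$. Furthermore,
\begin{equation}\label{Xi}
\Xi_m=\mathbf 1_{\Omega_1}E_1+\mathbf 1_{\Omega_2}E_2+O(1/m).
\end{equation}
Indeed, once $Q_i$ is replaced by $Q$, the two sides are periodic step functions of $\varphi_0$ with the same jumps and the same mean.

We claim that $\widetilde\Xi_m=\Xi_m\circ h_m^{-1}$ satisfies the assumptions of Lemma~\ref{antidiv}. The function $\beta(\varphi_i\circ h_m^{-1})$ jumps only across the smooth hypersurfaces $f_i(\{\varphi_i\in\mathbb Z\})$. The Lipschitz field $(Q_iC_iQ_i)\circ h_m^{-1}$ annihilates their normals. Hence $\dv\widetilde\Xi_m$ has no singular part. Away from the jumps,
\[
D\Xi_m=-\sum_i(Q_iC_iQ_i)\otimes\nabla\varphi_i+O(1)=-m\Big(\sum_iC_i\Big)\otimes n+O(1)=O(1).
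\]
As $h_m^{-1}$ is uniformly Lipschitz on $h(\B)$, the divergence of $\widetilde\Xi_m$ is bounded. Finally, for a continuous function $\zeta$, formulas \eqref{Dhm}--\eqref{Xi} give
\[
\int\zeta\,\widetilde\Xi_m\dd y=\int\zeta(h_m)J_{h_m}\Xi_m\dd x\longrightarrow\int\zeta(h)\,\chi\sum_it_iJ_iE_i\dd x=0 .
\]
This proves the claim. With $G_m$ from Lemma~\ref{antidiv}, the field $\mathbf B'=\mathbf B+\widetilde\Xi_m-G_m$ is divergence-free.

\smallskip
\emph{Step 3. The field in $\X$.} Repeat Step 2 with $E_i=A_i-A$, with $\ker Q_i$ spanned by $\nabla\varphi_i$, and without the change of variables. Now $E_in=0$ and $t_1E_1+t_2E_2=0$. We obtain a divergence-free field
\[
\mathbf A'=\mathbf A+\mathbf 1_{\Omega_1}(A_1-A)+\mathbf 1_{\Omega_2}(A_2-A)+o(1),
\]
with an error that tends to zero uniformly.

Take $h'=h_m$ with $m$ large, and remove the hypersurfaces $\B\cap\{\varphi_i\in\mathbb Z\}$ from the regular set. Since $h_m(\B)=h(\B)$, we have $|\mathbf B\circ h_m-B|<\rho$ on $\B$. Properties (1)--(3) now follow from \eqref{Dhm} and \eqref{Xi}. They also show that $\ZZ'$ has values in a compact subset of $\U$ when $m$ is large.
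\end{proof}

\subsection{Passing to the limit}
For $F,F'\in\M$ put
\begin{align*}
\mathsf D(F,F')&=|F'-F|^p+|T(F')-T(F)|+|K(F')-K(F)|,\\
\mathsf d(F,F')&=|F'-F|+|\det F'-\det F|+\min\Big\{1,\Big|\log\frac{\det F'}{\det F}\Big|\Big\}.
\end{align*}
The function $\mathsf d$ is a complete metric on $\M$. In integrals against a laminate the variable is $Z'=(F',A',B')$.

\begin{proposition}\label{scheme}
Let $e\colon\U\to(0,\infty)$ and $\Psi\colon\M\to[0,\infty)$ be continuous, and let $\theta<1$ and $C$ be constants with $|R|\le Ce$ on $\U$. Suppose that every $Z\in\U$ is the root of a sequence of laminates $\mu_k$ in $\U$ such that
\begin{enumerate}[\rm(a)]
\item $\limsup\int e\dd\mu_k\le\theta\,e(Z)$,
\item $\limsup\int\mathsf D(F,F')\dd\mu_k\le C\,e(Z)$,
\item $\int\mathsf d(F,F')\dd\mu_k\to0$,
\item $\int\Psi(F')\dd\mu_k\to\infty$.
\end{enumerate}
Let $\ZZ_0$ be a subsolution in $\U$ whose map is $g$, and let $\varepsilon>0$. Then there is a deformation $h$ that solves \eqref{EM} and satisfies {\rm(i)} of Theorem~\ref{thmA}, such that $\Psi(Dh)$ is not integrable on any nonempty open set and
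\begin{equation}\label{close}
\|Dh-Dg\|_{\LL^p}^p+|\E[h]-\E[g]|\le C'\int_\X e(\ZZ_0),
\end{equation}
where $C'=C'(C,\theta,p,d)$. If $|S|\le Ce$ on $\U$, then $h$ also solves \eqref{Cauchy}. If $\det F'=\det F$ at all nodes of the laminates, then one can achieve $|J_h-J_g|<\varepsilon$ a.e.
\end{proposition}

\begin{proof}
Fix $\theta<\theta_0<\theta_1<1$.

\smallskip
\emph{One stage.} Let a subsolution $\ZZ$ with map $h$, numbers $\varepsilon',\alpha\in(0,1)$ and finitely many balls $V\subset\X$ be given. We claim that there is a subsolution $\ZZ'$ with
\begin{gather}
\int_\X e(\ZZ')\le\theta_1\int_\X e(\ZZ),\qquad\int_\X\mathsf D(Dh,Dh')\le2C\int_\X e(\ZZ),\label{s1}\\
\int_\X\mathsf d(Dh,Dh')<\varepsilon',\qquad\int_V\Psi(Dh')>\frac1{\varepsilon'}\quad\text{for each }V,\label{s2}\\
\|h'-h\|_{\CC^{\alpha}}+\|(h')^{-1}-h^{-1}\|_{\CC^{\alpha}}<\varepsilon'.\label{s3}
\end{gather}

Let $x$ be a regular point that lies on none of the spheres $\partial V$. Choose a laminate $\mu_k$ with root $\ZZ(x)$ and $k$ large, and then a small $\eta$. Lemma~\ref{layers} applies on every sufficiently small ball $\Omega$ centered at $x$. By (a)--(d) and continuity, the resulting subsolution satisfies \eqref{s1} with $\Omega$ and $\theta_0$ in place of $\X$ and $\theta_1$. The mean of $\mathsf d(Dh,Dh')$ over $\Omega$ is as small, and the mean of $\Psi(Dh')$ as large, as we prescribe.

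By Vitali's theorem, finitely many disjoint balls of this kind, none meeting any $\partial V$, cover $\X$ up to a set of arbitrarily small measure. Apply Lemma~\ref{layers} in these balls one after another. By (1), each application leaves $h$ unchanged outside its own ball and disturbs $\ZZ$ there as little as we like. This gives \eqref{s1} and \eqref{s2}.

Once the finitely many laminates are fixed, (2) bounds the Lipschitz constants of the compactly supported functions $h'-h$ and $(h')^{-1}-h^{-1}$. Their suprema can still be made arbitrarily small. Interpolation gives \eqref{s3}. Under the last hypothesis of the proposition, (2) also allows us to achieve $|J_{h'}-J_h|<\varepsilon'$ a.e.

\smallskip
\emph{Iteration.} Let $V_1,V_2,\dots$ be balls forming a base of the topology of $\X$. Starting from $\ZZ_0$, we construct subsolutions $\ZZ_l$ with maps $h_l$. At stage $l$ we use the balls $V_1,\dots,V_l$, the exponent $\alpha=l/(l+1)$ and a number $\varepsilon'=\varepsilon_l<2^{-l-1}\min\{1,\varepsilon\}$. By Fatou's lemma, the inequalities $\int_{V_i}\Psi(Dh_l)>l$, $i\le l$, persist for all $\M$-valued fields in some $\LL^1$-neighborhood of $Dh_l$. We choose the later $\varepsilon_{l'}$ so small that the limit stays in this neighborhood.

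By \eqref{s3}, the maps $h_l$ and $h_l^{-1}$ converge in every H\"older norm of exponent less than one. The limits $h$ and $h^{-1}$ are inverse to each other. By \eqref{s2}, $Dh_l\to Dh$ in $\M$ almost everywhere and $J_{h_l}\to J_h$ in $\LL^1$. In particular $J_h>0$ a.e. The identity $\int_\X\zeta(h_l)J_{h_l}=\int_\Y\zeta$ passes to the limit for continuous $\zeta$. So $h$ carries $J_h\dd x$ to Lebesgue measure, and both $h$ and $h^{-1}$ preserve null sets. Property (i), the assertion on $\Psi$ and the last assertion are clear from the construction.

By \eqref{s1}, $\int e(\ZZ_l)\le\theta_1^l\int e(\ZZ_0)$. Hence $Dh_l\to Dh$ in $\LL^p$, while $T(Dh_l)\to T(Dh)$ and $K(Dh_l)\to K(Dh)$ in $\LL^1$. Summing the geometric series and using \eqref{trace}, we obtain \eqref{close}. Finally,
\[
\mathbf A_l=T(Dh_l)+R(\ZZ_l)\to T(Dh)\quad\text{in }\LL^1,
\]
which yields \eqref{EM}. If $|S|\le Ce$, we can also pass to the limit in
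\[
0=\int_\Y\mathbf B_l:D\zeta\dd y=\int_\X\big(K(Dh_l)+S(\ZZ_l)\big):D\zeta(h_l)\dd x,
\]
which yields \eqref{Cauchy}.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{secA}

Here $d=2$, and the component $B$ of a state plays no role; it is the same at all nodes below. Let $\sigma$ be the sign of $2-p$, and put
\[
\U=\{Z:\sigma R(Z)\text{ is positive definite}\},\qquad e=\sigma\tr R,
\]
and $\Psi(F)=|F|^p\log(2+|F|)$. Clearly $|R|\le e$ on $\U$.

\subsection{Two splittings}\label{two}
Fix $Z=(F,A,B)\in\U$. Let $v$ be a unit eigenvector for the larger eigenvalue of $\sigma R(Z)$, and let $r=e(Z)/4$. Then $\sigma R(Z)-r\,v\otimes v$ is positive definite. For large $\gamma$ put $t=r/(pc\gamma^p)$.

First we concentrate the defect. Split $Z$, with normal $v^\perp$ and weights $t$ and $1-t$, into $Z_i=(F,A_i,B)$, where
\[
A_2=A-\sigma r\,v\otimes v,\qquad A_1=A_2+\frac{\sigma r}t\,v\otimes v .
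\]
Both states lie in $\U$.

Then we shear the thin layer. Let $n=v$ if $p>2$ and $n=v^\perp$ if $p<2$, and let $b=Fn^\perp/|Fn^\perp|$. Here $\perp$ denotes rotation by a right angle. Split $Z_1$, with equal weights, into
\[
Z_\pm=(F\pm\gamma\,b\otimes n,\;A_1,\;B).
\]
Since $n\cdot F^{-1}b=0$, the determinant does not change. By Lemma~\ref{asym}, as $\gamma\to\infty$,
\begin{equation}\label{key}
\frac tr\,\sigma R(Z_\pm)\longrightarrow v\otimes v-\frac\sigma p\,(I-p\,n\otimes n)=\frac I{p^*},
\qquad p^*=\max\Big\{p,\frac p{p-1}\Big\}.
\end{equation}
Thus $Z_\pm\in\U$ for large $\gamma$.

\subsection{Conclusion}
The laminate $\mu=(1-t)\delta_{Z_2}+\frac t2\delta_{Z_+}+\frac t2\delta_{Z_-}$ satisfies
\[
\int e\dd\mu\longrightarrow\Big(\frac34+\frac14\cdot\frac2{p^*}\Big)e(Z).
\]
The factor is less than one precisely because $p\ne2$. This is (a) of Proposition~\ref{scheme}. Conditions (b)--(d) follow from Lemma~\ref{asym}, since $t\gamma^p=e(Z)/(4pc)$, $t\gamma\to0$ and $t\gamma^p\log\gamma\to\infty$.

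As the initial subsolution take $(g,\sigma LI,0)$ with a large constant $L$. If $g$ solves \eqref{EM}, take instead $(g,T(Dg)+\sigma LI,0)$ with a small $L>0$. Then \eqref{close} gives (iii). \qed

\section{Proof of Theorem~\ref{thmB}}

\subsection{Choice of parameters}
In case (A) put $P(j)=-jH'(j)$, which is positive for small $j$. Convexity gives $H(j)\le H(1)+P(j)/j$ for such $j$. As $H(0+)=\infty$, it follows that $H+P\le3P/j$ near zero. Fix, once and for all, a sequence $j_k\to0$ along which
\begin{equation}\label{omega}
\omega_k^2:=\frac{P(j_k)}{H(j_k)+P(j_k)}\in\Big[\frac{j_k}3,\,1\Big]
\end{equation}
has a limit $\alpha\in[0,1]$. Here $\omega_k>0$. In case (B) put $\omega_k=1$ and $\alpha=1$.

On the nonempty interval
\begin{equation}\label{range}
\max\{0,\,p/d-1\}<s<\min\{p-1,\,p/d\}
\end{equation}
consider the function
\[
\kappa(s)=\frac{p-d\alpha s}{d-p+ds}.
\]
Its numerator and denominator are positive, and it is strictly decreasing. If $p\ge d$, it tends to $\infty$ at the left endpoint. If $p<d$, then $J_g$ is constant. In either case we can choose an open interval $\mathcal J$, compactly contained in \eqref{range}, and a constant $c_0>0$ such that
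\begin{equation}\label{c0}
c_0J_g(x)\in\mathcal I:=\kappa(\mathcal J)\qquad\text{for all }x\in\overline\X .
\end{equation}

\subsection{Compressed shears}
Let $F\in\M$, let $n$ be a unit vector, and write $(\cof F)n=c_1\nu$ with $c_1>0$ and $|\nu|=1$. Put
\[
Q=I-\nu\otimes\nu,\qquad L_k=Q+\omega_k^{-1}\nu\otimes\nu .
\]
The rescaling $L_k$ is needed only for weak barriers, such as logarithmic ones, for which $\alpha=0$.

\begin{lemma}\label{atoms}
Let $b\perp\nu$ be a unit vector and let $s\in\mathcal J$. There are $F_k\in\M$ and numbers $\gamma_k\to\infty$, $N_k\asymp\gamma_k^p$, such that $F_k=F$ on $n^\perp$ and
\begin{gather}
F_kn=\gamma_kb+\frac{\det F_k}{c_1}\,\nu,\qquad\det F_k=O(\omega_k^2),\label{a1}\\
N_k^{-1}T(F_k)\to(1+s)I-p\,n\otimes n,\label{a2}\\
N_k^{-1}L_kK(F_k)L_k\to p\,b\otimes b-s\,(\alpha Q+\nu\otimes\nu).\label{a3}
\end{gather}
Moreover, $|DW(F_k)|/N_k\to\infty$, and $\det F_k\to0$ in case {\rm(A)}. The constant in $\gamma_k^p\le CN_k$ depends only on $W$.
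\end{lemma}

\begin{proof}
A matrix that equals $F$ on $n^\perp$ and sends $n$ to $\gamma b+(j/c_1)\nu$ has determinant $j$. So only $\gamma_k$, $\det F_k$ and $N_k$ have to be specified.

In case (A) take $\det F_k=j_k$ and $N_k=c\gamma_k^p=(H(j_k)+P(j_k))/s$. Then
\[
T(F_k)=T_\Phi(F_k)+sN_kI,\qquad K(F_k)=K_\Phi(F_k)-s\,\omega_k^2N_kI .
\]
Since $F_k^\top\nu=(j_k/c_1)n$, Lemma~\ref{asym} and \eqref{omega} give
\[
K_\Phi(F_k)\nu=(j_k/c_1)\,D\Phi(F_k)n=o(\omega_k^2N_k).
\]
So $L_k$ does not affect the limit of $K_\Phi(F_k)/N_k$, and \eqref{a2}, \eqref{a3} follow from Lemma~\ref{asym}.

In case (B) take $\det F_k=j$, where $s=(p-1)/(1+j^{p-1})$, together with $\gamma_k=k$ and $N_k=W(F_k)$. Then \eqref{a2} and \eqref{a3} follow from
\[
\frac{T(F_k)}{N_k}=(1+s)I-p\,\frac{F_k^\top F_k}{|F_k|^2},\qquad
\frac{K(F_k)}{N_k}=p\,\frac{F_kF_k^\top}{|F_k|^2}-sI .
\]

In both cases $F^{-1}b\perp n$, and
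\begin{equation}\label{inverse}
F_k^{-1}=F^{-1}\ \text{ on }\nu^\perp,\qquad F_k^{-1}\nu=\frac{c_1}{\det F_k}\,\big(n-\gamma_kF^{-1}b\big).
\end{equation}
By \eqref{a3}, the vector $K(F_k)\nu$ is $O(N_k)$, and its $\nu$-component is asymptotic to $-s\omega_k^2N_k$. Hence the length of $DW(F_k)^\top\nu=F_k^{-1}K(F_k)\nu$ is at least a positive multiple of $\gamma_kN_k$ for large $k$.
\end{proof}

\subsection{The cone of admissible defects}
For a unit vector $n$ put $\Pi_n=(I-n\otimes n)/(d-1)$, so that $\tr\Pi_n=1$. A \emph{generator} for $F\in\M$ is a pair
\[
(\Pi_n,\kappa\Sigma)\in\Sym\times\Sym,\qquad\kappa\in\mathcal I,\quad\Sigma\ge0,\quad\tr\Sigma=1,\quad\Sigma(\cof F)n=0 .
\]
It is a pair of defects that fits into a single layer with normal $n$. Let $\mathcal C_F$ be the convex cone spanned by the generators, and put
\[
\U=\big\{Z=(F,A,B):\ (R(Z),S(Z))\in\inter\mathcal C_F\big\},\qquad e=\tr R .
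\]
If $F_k\to F$, every generator for $F$ is a limit of generators for $F_k$, obtained by rotating $\Sigma$. So $\U$ is open, by Lemma~\ref{cones}. On $\U$ both defects are positive definite, and $|R|+|S|\le(1+\sup\mathcal I)\,e$.

\begin{lemma}\label{start}
For all $F\in\M$ and $\kappa\in\mathcal I$ we have $(I,\kappa I)\in\inter\mathcal C_F$.
\end{lemma}

\begin{proof}
After rotations we may assume that $F$ is diagonal. In the standard basis,
\[
(I,\kappa I)=\frac1{d-1}\sum_{i\ne j}(\Pi_{\mathbf e_i},\;\kappa\,\mathbf e_j\otimes\mathbf e_j)\in\mathcal C_F .
\]
Suppose that a linear functional $(M,N)\in\Sym\times\Sym$ is nonnegative on $\mathcal C_F$ and vanishes at $(I,\kappa I)$. We must show that it is zero. It vanishes on every term of the sum. Since $\kappa$ can be moved in both directions, $N_{jj}=0$ and $M:\Pi_{\mathbf e_i}=0$ for all $i,j$. Thus $M$ and $N$ have zero diagonals.

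The set of generators is invariant under simultaneous conjugation by diagonal matrices with entries $\pm1$. Averaging over these matrices leaves the diagonal part of a generator, on which the functional vanishes. Being nonnegative, the functional therefore vanishes on all generators. Varying $\kappa$, $n$ and $\Sigma$, we get $M=N=0$.
\end{proof}

\subsection{The splitting}
Fix $\delta>0$ so that
\begin{equation}\label{delta}
\delta\,p\,(d-1)\,(d+1/\kappa)<1\qquad\text{for all }\kappa\in\mathcal I .
\end{equation}
Let $Z=(F,A,B)\in\U$ have defects $(R,S)$. By Carath\'eodory's theorem, $(R,S)$ is a positive combination of at most $d(d+1)$ generators. The coefficients add up to $e(Z)$. Put
\[
r=\frac{e(Z)}{2d(d+1)} .
\]
For the generator with the largest coefficient we have
\begin{equation}\label{rest}
(R,S)-r\,(\Pi_n,\kappa\Sigma)\in\tfrac12(R,S)+\mathcal C_F\subset\inter\mathcal C_F .
\end{equation}
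Let $\nu$ be as above. After a small change of $\Sigma$, which keeps the left-hand side in $\inter\mathcal C_F$, we may assume that $\Sigma$ is positive definite on $\nu^\perp$. Let $b$ be a unit eigenvector for its largest eigenvalue; this eigenvalue is at least $1/(d-1)$. Write $\kappa=\kappa(s)$ with $s\in\mathcal J$, take $F_k$ from Lemma~\ref{atoms}, and put
\[
t_k=\frac{\delta r}{N_k},\qquad A_*=A-r\Pi_n,\qquad B_*=B-\frac{r\kappa}{\det F}\,\Sigma .
\]
Then $Z$ splits, with normal $n$ and weights $t_k$ and $1-t_k$, into
\begin{align*}
Z_k&=\Big(F_k,\;A_*+\frac r{t_k}\Pi_n,\;B_*+\frac{r\kappa}{t_k\det F_k}\Sigma\Big),\\
Z_k^*&=\Big(\frac{F-t_kF_k}{1-t_k},\;A_*,\;B_*\Big).
\end{align*}
Since $p>1$, we have $t_kF_k\to0$. So $Z_k^*\to(F,A_*,B_*)$, which lies in $\U$ by \eqref{rest}. The heart of the proof is that the layer is admissible too.

\begin{lemma}\label{heart}
$Z_k\in\U$ for all large $k$.
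\end{lemma}

\begin{proof}
By Lemma~\ref{atoms}, and since $L_k\Sigma L_k=\Sigma$ and $(\det F_k)L_kB_*L_k=O(1)$,
\begin{equation}\label{limit}
\frac{t_k}r\big(R(Z_k),\;L_kS(Z_k)L_k\big)\longrightarrow(R_\infty,S_\infty),
\end{equation}
where
\begin{align*}
R_\infty&=\Pi_n-\delta\big((1+s)I-p\,n\otimes n\big),\\
S_\infty&=\kappa\Sigma-\delta p\,b\otimes b+\delta s\,(\alpha Q+\nu\otimes\nu).
\end{align*}
Let $\mathcal C_k$ be the image of $\mathcal C_{F_k}$ under $(R,S)\mapsto(R,L_kSL_k)$. Let $\mathcal C$ be the closed convex cone of all limits of sequences from $\mathcal C_k$. By Lemma~\ref{cones} it suffices to show that $(R_\infty,S_\infty)\in\inter\mathcal C$.

Note that $\mathcal C_k$ contains
\begin{equation}\label{gen}
\big(|w|^2\Pi_{n'},\;\kappa'L_kw\otimes L_kw\big)\qquad\text{whenever }\kappa'\in\mathcal I\text{ and }n'\perp F_k^{-1}w .
\end{equation}
We obtain from this two families of elements of $\mathcal C$.

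\smallskip
\emph{Layers with an arbitrary direction in $\X$.} Let $n'\ne\pm n$ be a unit vector. Choose $v\perp n'$ with $v\cdot n=1$, and put $w_k=F_kv/\gamma_k$. By \eqref{a1}, both $w_k$ and $L_kw_k$ tend to $b$. Hence $(\Pi_{n'},\kappa'b\otimes b)\in\mathcal C$. By closedness this holds for all $n'$.

A matrix $R_1\in\Sym$ with eigenvalues $r_i$ and orthonormal eigenvectors $n_i$ equals $\sum_i\big(\frac{\tr R_1}{d-1}-r_i\big)\Pi_{n_i}$. The coefficients are positive when $R_1$ is near a given positive multiple of $I$. For such $R_1$,
\begin{equation}\label{f1}
\big(R_1,\;\kappa'(\tr R_1)\,b\otimes b\big)\in\mathcal C,\qquad\kappa'\in\mathcal I .
\end{equation}

\smallskip
\emph{Layers with an arbitrary direction in $\Y$.} Let $u\in\R^d$ with $u\cdot\nu\ne0$, and put $w_k=L_k^{-1}u$. By \eqref{inverse},
\[
F_k^{-1}w_k=F^{-1}Qu+(u\cdot\nu)\,\frac{c_1\omega_k}{\det F_k}\,\big(n-\gamma_kF^{-1}b\big).
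\]
The ratio $\omega_k/\det F_k$ is bounded below by a positive number. So the line spanned by this vector tends to the line spanned by $F^{-1}b$, which is orthogonal to $n$. We can therefore use \eqref{gen} with normals $n_k'\to n$. Also $|w_k|^2\to\ell(u\otimes u)$, where $\ell$ is the linear functional
\[
\ell(S)=S:(Q+\alpha\,\nu\otimes\nu).
\]
Thus $(\ell(u\otimes u)\Pi_n,\kappa\,u\otimes u)\in\mathcal C$, and by closedness this holds for all $u$. Taking sums, we find that
\begin{equation}\label{f2}
\big(\kappa^{-1}\ell(S_2)\,\Pi_n,\;S_2\big)\in\mathcal C\qquad\text{for all }S_2\ge0 .
\end{equation}

\smallskip
\emph{Combining the two families.} The sum of \eqref{f1} and \eqref{f2} is
\[
\Theta(R_1,S_2,\kappa')=\big(R_1+\kappa^{-1}\ell(S_2)\Pi_n,\;\;\kappa'(\tr R_1)\,b\otimes b+S_2\big).
\]
Put $r_\circ=\delta(p-1-s)$, which is positive by \eqref{range}, and
\[
S_\circ=S_\infty-\kappa d\,r_\circ\,b\otimes b .
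\]
By \eqref{delta}, $\delta p+\kappa d\,r_\circ<\kappa/(d-1)$. In view of the choice of $\Sigma$ and $b$, the matrix $S_\circ$ is positive definite. Using $p-d\alpha s=\kappa(d-p+ds)$, we compute
\[
\ell(S_\circ)=\kappa-\delta(p-d\alpha s)-\kappa d\,r_\circ=\kappa\big(1-\delta p(d-1)\big).
\]
On the other hand, $R_\infty=r_\circ I+\big(1-\delta p(d-1)\big)\Pi_n$. Hence
\[
(R_\infty,S_\infty)=\Theta(r_\circ I,S_\circ,\kappa).
\]
A neighborhood of $(r_\circ I,S_\circ,\kappa)$ is mapped by $\Theta$ into $\mathcal C$. The differential of $\Theta$ at this point is onto: use $S_2$ to match the second component, $R_1$ to match the first, and $\kappa'$ to keep $\kappa'\tr R_1$ fixed. So $(R_\infty,S_\infty)\in\inter\mathcal C$.
\end{proof}

\subsection{Conclusion}
We check the hypotheses of Proposition~\ref{scheme} for $\mu_k=t_k\delta_{Z_k}+(1-t_k)\delta_{Z_k^*}$. By \eqref{limit},
\[
\int e\dd\mu_k\longrightarrow r\tr R_\infty+e(Z)-r=\Big(1-\frac{\delta\,(d-p+ds)}{2d(d+1)}\Big)e(Z).
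\]
Since $d-p+ds$ has a positive lower bound on $\mathcal J$, this gives (a). Condition (b) follows from Lemma~\ref{atoms}, from $|K|\le|L_kKL_k|$ and from $t_kN_k=\delta r$. Condition (c) holds because $t_k\gamma_k\to0$ and $\det F_k$ is bounded. For (d) take
\[
\Psi(F)=\min\Big\{|F|^p\log(2+|F|),\;|DW(F)|,\;\frac{|F|^p}{\det F}\Big\},
\]
omitting the last entry in case (B). Lemma~\ref{atoms} shows that $\Psi(F_k)/N_k\to\infty$.

It remains to find an initial subsolution. By \eqref{c0} and Lemma~\ref{start}, $(I,c_0J_gI)\in\inter\mathcal C_{Dg}$ on the compact set $\overline\X$. The defects of $(g,LI,Lc_0I)$, divided by $L$, tend uniformly to this pair as $L\to\infty$. So this triple is a subsolution in $\U$ for large $L$. If $g$ solves both equations, take instead
\[
\mathbf A=T(Dg)+LI,\qquad\mathbf B\circ g=K(Dg)/J_g+Lc_0I
\]
with a small $L>0$. The defects are then exactly $L(I,c_0J_gI)$, and \eqref{close} gives (iii).

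Proposition~\ref{scheme} now yields a deformation that solves \eqref{EM} and \eqref{Cauchy}. None of the entries of $\Psi(Dh)$ is integrable on any nonempty open set. This proves (ii) and the assertion on $DW(Dh)$. Since $|Dh|^p\in\LL^1$, it also proves the assertion on $J_h$ in case (A). \qed

\subsection{Proof of Theorem~\ref{disk}}
If $p=2$ and $H\equiv0$, a homeomorphic solution is harmonic by Theorem~\ref{known}, and so it is the identity. Otherwise let $g$ be the identity, and apply Theorem~\ref{thmA} if $H\equiv0$ and Theorem~\ref{thmB} if $H$ is a barrier. \qed

\section{Examples}

\begin{example}[A clamped neo-Hookean ball]
Let $\X$ be the unit ball of $\R^3$, let $g$ be the identity, and let
\[
W(F)=\tfrac12|F|^2+\tfrac12(\det F-1)^2-\log\det F+1 .
\]
This energy is polyconvex, and the identity is stress-free. By Theorem~\ref{thmB}, the identity is a limit, in $\W^{1,2}$ and in energy, of homeomorphisms that fix the sphere, solve both equilibrium equations, and are Lipschitz on no open set. So smallness of the energy excess yields no regularity for these equations.
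\end{example}

\begin{example}[Ogden materials]
In dimension three consider
\[
W(F)=\sum_{m}a_m\sum_i\lambda_i^{p_m}+\sum_{m}b_m\sum_{i<j}(\lambda_i\lambda_j)^{q_m}+H(\det F),
\]
with finite sums, $a_m,b_m>0$, $p_m,q_m\ge1$ and a barrier $H$. These are the model energies of Ball's existence theory \cite{Ba77}. Theorem~\ref{thmB} applies whenever $p=\max p_m>\max q_m$. If moreover $p\ge3$, every $g$ is a limit of equilibria, however large $p$ is and however fast $H$ blows up. The Mooney-Rivlin energy, for which the two maxima are equal, is not covered.
\end{example}

\section{Beyond the energy exponent}

The solutions constructed so far have no integrability to spare. For the $p$-harmonic energy, a small gain of integrability does not restore Theorem~\ref{known}.

\begin{proposition}
Let $d=2$ and $W(F)=|F|^p$, where $1<p<\infty$ and $p\ne2$. There is $q=q(p)>p$ such that every $g$ is a uniform limit of deformations of class $\W^{1,q}$ that solve \eqref{EM}.
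\end{proposition}

\begin{proof}
Put $M(Z)=1+|F|^p+e(Z)$, and take $\gamma^p=\Lambda M(Z)$ in \S\ref{two}. Then $|F|^p+|A_2|\le C\gamma^p/\Lambda$. Since $T$ is homogeneous of degree $p$, the convergence in \eqref{key} as $\Lambda\to\infty$ is uniform in $Z$. Fix $\Lambda$ and $\vartheta<1$, depending only on $p$, such that $Z_\pm\in\U$ and $t\,e(Z_\pm)\le\vartheta r$. We have $M(Z_2)\le M(Z)$ and $M(Z_\pm)\le C\Lambda M(Z)$. For $\tau>0$ let $\tilde e=eM^\tau$ and $q=p(1+\tau)$. Then
\begin{gather*}
\int\tilde e\dd\mu\le\frac{3+\vartheta(C\Lambda)^\tau}4\,\tilde e(Z),\\
\int\big(\mathsf D(F,F')+|F'-F|^q\big)\dd\mu\le C'\tilde e(Z).
\end{gather*}
The first factor is less than one for small $\tau$.

Now run the proof of Proposition~\ref{scheme} with $\tilde e$ in place of $e$ and with $|F'-F|^q$ added to $\mathsf D$, omitting \eqref{s2}. The maps $h_l$ converge in $\W^{1,q}$. The Jacobians converge uniformly and stay close to $J_g$, because the splittings preserve the determinant. The rest of the proof is unchanged.
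\end{proof}

A $p$-harmonic map is determined by its boundary values. So if $g$ is not $p$-harmonic, then neither are the solutions sufficiently close to it.

\begin{question}
For $d=2$, $W=|F|^p$ and $p\ne2$, what is the supremum of the exponents $q$ for which \eqref{EM} has a homeomorphic solution in $\W^{1,q}$ that is not $p$-harmonic?
\end{question}

The non-injective singular solutions $x/|x|$, for $p<2$, and $(|x|^{(p-2)/(p-1)},0)$, for $p>2$, suggest the value $\max\{2,2p-2\}$. We have not proved this.

\end{document}
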